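\documentclass[a4paper]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Undecidability of contraction in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a virtual endomorphism
of a non-abelian free group is contracting, or whether a covering
correspondence of finite graphs is expanding.
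The first statement extends to every finitely generated large group.
We reduce both problems to a tiling problem of a very restricted kind,
in which each row is a running sum computed from the previous row,
and we show by a self-simulating construction that this tiling problem
is undecidable. As an application we show that, unlike for Thurston maps,
a correspondence without Levy cycles need not be expanding.
\end{abstract}

\maketitle


\section{Introduction and statement of results}
\label{sec:intro}

Expanding dynamical systems can often be reconstructed
from a finite amount of algebraic data.
The classical instance is Shub's theorem that an expanding map
of a closed manifold is determined by its action
on the fundamental group \cite{Shu69}.
For partially defined coverings, such as a hyperbolic rational map
near its Julia set, the corresponding object is a
\emph{virtual endomorphism}, that is, a homomorphism into a group
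from one of its subgroups of finite index.
When the group is free, a virtual endomorphism is represented by a
\emph{covering correspondence}: a pair of maps between two finite graphs,
one of which is a covering.
These models underlie the theory of iterated monodromy groups
\cite{Nek05, Nek14}, homotopy shadowing \cite{IshSmi10},
and the study of rational maps by elastic graphs \cite{Thu20, PilThu21}.
The reconstruction of an expanding system requires
the virtual endomorphism to be \emph{contracting}:
some iterate must shorten all long elements by a definite factor.
This is therefore the first thing one needs to know about a given example.

Contraction, when it holds, can be confirmed by a finite computation
\cite[\S2.11]{Nek05}. The difficulty is to know when to stop looking.
In the cases that are understood, the failure of contraction
has a finite witness too.
For $\bZ^n$ the witness is an eigenvalue.
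For Thurston maps that are not quotients of torus maps,
Bartholdi and Dudko \cite{BarDud18} proved that the only obstruction
to expansion is a \emph{Levy cycle}, a periodic homotopy class of curves,
and they obtained a decision procedure.
For groups acting faithfully on a rooted tree there are criteria
under restrictions on the activity of the generators
\cite{BonNek03, Nek23}, and small automata have been treated
one at a time \cite{DavEldRee13}.
To our knowledge it has been unknown whether
a decision procedure exists for free groups in general.

There are several negative results on neighboring questions.
The order problem for automaton groups is undecidable \cite{Gil18},
even for contracting ones \cite{BarMit20}.
These theorems follow the fate of one specially prepared word,
whereas contraction is a statement about all words.
Statements about all \emph{positive} words can be handled
by tilings, as in Gillibert's work on automaton semigroups \cite{Gil14},
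and the tiling problem is undecidable even for
four-way deterministic tile sets \cite{KarPap99, Luk09}.
In a free group, however, a word may change direction.
A subword $a^{-1}b$ corresponds to a tiling folded along a vertical line,
and a tile set that cannot tile the plane may still admit folded tilings.
See \cite{DGKPR16} for related questions about automata and tilings.

Our aim is to construct tilings in which the folds disappear.
We need two properties at once:
\begin{quote}
\begin{center}
\textbf{(A) \emph{Reversibility}}
\quad and \quad \textbf{(B) \emph{Cancellation}}
\end{center}
\end{quote}
Here (A) means that a row can be reconstructed in both directions
from one of its entries and the previous row;
this is what produces a covering map.
Property (B) means that the two letters at a fold $a^{-1}b$
have images that cancel.
Both hold if each row is the running sum of a function
of the previous row. Such rules are permutive one-way cellular automata,
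whose connection with automaton groups was studied by
Delacourt and Ollinger \cite{DelOll17}.
They are awkward to compute with, because information flows
in one direction only and is never overwritten.
We show that they can nevertheless simulate themselves,
and we deduce the following

\begin{theorem}
\label{thm:main}
Let $G$ be a non-abelian free group of finite rank.
No algorithm decides whether a given virtual endomorphism of $G$
is contracting. No algorithm decides whether a given
covering correspondence of finite graphs is expanding.
\end{theorem}

The first statement holds, more generally, whenever $G$ is
finitely generated and \emph{large}, meaning that
a subgroup of finite index maps onto a non-abelian free group.
This covers, for instance, fundamental groups of closed hyperbolic surfaces.

Self-simulation is due to G\'acs \cite{Gac01}, and we follow the form
given to it by Durand, Romashchenko and Shen \cite{DRS12}.
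Zinoviadis \cite{Zin16} adapted it to reversible cellular automata,
using communication in both directions.
The removal of intermediate results by computing them a second time
goes back to Bennett \cite{Ben73}.
What is needed here in addition is a simulation that itself satisfies
(A) and (B).

The paper is organized as follows.
Section~\ref{sec:theory} contains the definitions,
introduces a class of rules that we call cascades,
and expresses contraction as a tiling problem for cascades.
In Section~\ref{sec:sim} we show how one cascade can simulate another.
In Section~\ref{sec:self} we use this to build an infinite tower
of simulations, which makes the tiling problem undecidable.
In Section~\ref{sec:appl} we prove Theorem~\ref{thm:main},
its extension to large groups, and the existence of
non-expanding correspondences without Levy cycles.


\section{Abstract theory}
\label{sec:theory}

\subsection{Virtual endomorphisms}

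Let $G$ be an infinite finitely generated group, with word length $\ell$.

\begin{definition}
A \emph{virtual endomorphism} of $G$ is a homomorphism
$\phi \colon \Dom\phi \to G$, where $\Dom\phi$ is a subgroup
of finite index in $G$. Put
\[
\lambda_n(\phi) := \limsup_{g \in \Dom\phi^n,\ \ell(g)\to\infty}
\frac{\ell(\phi^n(g))}{\ell(g)},
\qquad
\rho(\phi) := \limsup_{n\to\infty} \lambda_n(\phi)^{1/n}.
\]
We say that $\phi$ is \emph{contracting} if $\rho(\phi) < 1$.
\end{definition}

This is the definition in \cite[\S2.11]{Nek05}.
Changing the generating set multiplies $\lambda_n$ by a factor
bounded independently of $n$, and so does not affect $\rho$.
As the input of an algorithm, $\phi$ is given by a finite list
of generators of $\Dom\phi$ together with their images.

\subsection{Automata and correspondences}

Let $S$ and $X$ be finite sets and let $F$ be the free group on $S$.
We write $\ell(g)$ for the reduced length of $g \in F$ and
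$\|g\| = \lim_k \ell(g^k)/k$ for its cyclically reduced length.

\begin{definition}
An \emph{automaton} assigns to each $s \in S$ a permutation
$x \mapsto x\cdot s$ of $X$, and to each pair $(x,s) \in X \times S$
a \emph{section} $s|_x \in S \cup \{1\}$.
\end{definition}

The permutations extend to a right action of $F$,
and the sections extend to $F$ by
\begin{equation}
\label{eq:cocycle}
(gh)|_x = g|_x \, h|_{x\cdot g}.
\end{equation}
Both extend from letters to words $v \in X^n$ by the rules
\[
(xv)\cdot g = (x\cdot g)(v \cdot g|_x),
\qquad
g|_{xv} = (g|_x)|_v ,
\]
and \eqref{eq:cocycle} remains true with $v$ in place of $x$.
We always have $\ell(g|_v) \leq \ell(g)$.
If $v\cdot g = v$ then $(g^k)|_v = (g|_v)^k$,
so also $\|g|_v\| \leq \|g\|$.

Let $\Gamma_n$ be the graph with vertex set $X^n$ and with
an edge $(v,s)$ from $v$ to $v\cdot s$ for each $s \in S$.
Thus $\Gamma_0$ is a rose with fundamental group $F$.
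There are two maps $\Gamma_n \to \Gamma_0$: a covering,
which sends $(v,s)$ to $s$, and a second map, which sends $(v,s)$ to $s|_v$.
For $n=1$ this pair is the \emph{covering correspondence} of the automaton,
and for general $n$ it is the $n$-th iterate of that correspondence.
A closed curve in $\Gamma_n$ is a pair $(v,g)$ with $v\cdot g = v$.
Its two images are $g$ and $g|_v$.

\begin{definition}
\label{def:exp}
The correspondence is \emph{expanding} if there are $n \geq 1$
and $\lambda < 1$ such that $\|g|_v\| \leq \lambda \|g\|$
for every closed curve $(v,g)$ in $\Gamma_n$.
A \emph{Levy cycle} is a closed curve $(v,g)$ in some $\Gamma_n$, $n \geq 1$,
such that $g \neq 1$ and $g|_v$ is conjugate to $g$.
\end{definition}

\begin{remark}
The two words ``expanding'' and ``contracting'' refer to opposite
directions of time: the map $g \mapsto g|_v$ pulls curves back.
Expansion can also be phrased by asking that the second map
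$\Gamma_n \to \Gamma_0$ be homotopic to one with Lipschitz constant
less than $1$, see \cite{Thu19}. We do not use this reformulation.
\end{remark}

Fix $o \in X$. The formula $\phi(g) := g|_o$ defines a virtual
endomorphism of $F$ whose domain is the stabilizer of $o$.
The domain of $\phi^n$ is the stabilizer of the word $o^n$,
and $\phi^n(g) = g|_{o^n}$.
The automaton is \emph{recurrent} if $F$ is transitive on $X$
and $\phi$ is onto. In this case $F$ is transitive on each $X^n$,
by induction on $n$: first move the initial letter to $o$,
and then use surjectivity to move the rest of the word.

\subsection{Cascades}

Let $A = (\bZ/2)^m$. We call its elements \emph{symbols},
and index their bits by $r = 0, \ldots, m-1$.

\begin{definition}
A \emph{cascade} of width $m$ is a triple of maps
$f, p^0, p^1 \colon A \to A$.
We say that $a \in A$ \emph{forbids} the value $c \in \{0,1\}$
of bit $r$ if $p^c_r(a) = 1$, and that $a$ \emph{admits} $x \in A$
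if it forbids none of the bits of $x$.
A \emph{row} is a map $\bZ \to A$. The row $y$ \emph{follows} the row $x$
if for every $i \in \bZ$
\begin{equation}
\label{eq:follow}
x(i) \text{ admits } y(i)
\qquad\text{and}\qquad
y(i+1) = y(i) + f(x(i)).
\end{equation}
\end{definition}

A \emph{diagram} is a sequence of rows $(x_t)_{t\in\bZ}$
in which each $x_t$ follows $x_{t-1}$.
A \emph{strip of height $h$} is a finite sequence $x_0, \ldots, x_h$
with the same property; in particular, any row is a strip of height $0$.
An \emph{$R$-patch} is an array of symbols $x_t(i)$,
$0 \leq t \leq R$, $0 \leq i < R$, satisfying the conditions
\eqref{eq:follow} wherever their terms are defined.
By compactness and translation invariance, a cascade that has
an $R$-patch for every $R$ has a diagram.

\subsection{The automaton of a cascade}

Let $\Sigma = (f,p^0,p^1)$ be a cascade. We put
\[
S := A \sqcup \{\tau,\eta\},
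\qquad
X := A \sqcup \{s^-, s^+ : s \in S\},
\]
so that a symbol serves both as a generator and as a vertex.
The automaton $\cA(\Sigma)$ is defined as follows.
\begin{itemize}
\item A generator $a \in A$ acts on $A$ by $x \mapsto x + f(a)$
and fixes the other vertices. If $x \in A$ is admitted by $a$
then $a|_x := x$.
\item The generator $\tau$ permutes $X$ in a single cycle.
\item The generator $\eta$ fixes $A$ and exchanges $s^-$ with $s^+$
for each $s \in S$. We put $\eta|_{s^-} := s$.
\item All remaining sections are equal to $1$.
\end{itemize}
The only purpose of $\tau$ and $\eta$ is to make the automaton recurrent.
Indeed, $\tau$ is transitive, and if $o\cdot\tau^j = s^-$ and
$s^+\cdot\tau^{j'} = o$ then $\phi(\tau^j\eta\tau^{j'}) = s$.

\begin{theorem}
\label{thm:abstract}
Let $\Sigma$ be a cascade, and consider the correspondence and the
virtual endomorphism $\phi$ of $\cA(\Sigma)$.
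If $\Sigma$ has no diagram, then the correspondence is expanding
and $\rho(\phi) < 1$.
If $\Sigma$ has a diagram, then the correspondence is not expanding
and $\rho(\phi) = 1$.
\end{theorem}

\begin{proof}
The two cases rest on one lemma each.

\begin{lemma}
\label{lem:fold}
Let $R \geq 1$. If there are $g \in F$ and $v \in X^R$ with
$\ell(g) = \ell(g|_v) = 2R$, then $\Sigma$ has an $R$-patch.
\end{lemma}

\begin{proof}
Call an edge $(x,s)$ of $\Gamma_1$ \emph{live} if $s|_x \neq 1$.
Write $v = v_1 \ldots v_R$. Since taking sections never increases length,
$\ell(g|_{v_1}) = 2R$. Hence the path in $\Gamma_1$ that starts at $v_1$
and spells the reduced word $g$ uses only live edges,
and no two consecutive sections along it cancel.

No $\tau$-edge is live. A live $\eta$-edge joins $s^-$ to $s^+$,
and no other live edge meets either of these vertices.
Our path has length at least $2$ and does not backtrack,
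so it contains no such edge. Thus $g$ is a word in $A^{\pm1}$.
It has no subword $a^{-1}b$ with $a,b \in A$:
the two edges would have the same initial vertex $x$,
and their contribution to $g|_{v_1}$ would be $x^{-1}x$.
Therefore $g = g_1 g_2^{-1}$ without cancellation,
where $g_1$ and $g_2$ are positive words in $A$.

By \eqref{eq:cocycle}, $g|_v = g_1|_v\,(g_2|_{v\cdot g})^{-1}$,
so neither factor loses any length. Taking the longer of the two,
we obtain a positive word $w$ in $A$ and a word
$u = u_1 \ldots u_R \in X^R$ with $\ell(w|_u) = \ell(w) \geq R$.
For $0 \leq t \leq R$, the element $w_t := w|_{u_1\ldots u_t}$
is then a positive word in $A$ of length $\ell(w)$.
Denote its letters by $x_t(0), x_t(1), \ldots$

For $t \geq 1$, the path that starts at $u_t$ and spells $w_{t-1}$
is live, and the section of each of its edges is the initial vertex
of that edge. So its successive vertices are $x_t(0), x_t(1), \ldots$
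This says that $x_{t-1}(i)$ admits $x_t(i)$ and that
$x_t(i+1) = x_t(i) + f(x_{t-1}(i))$, as required.
\end{proof}

\begin{lemma}
\label{lem:curve}
If $\Sigma$ has a diagram, then for every $n \geq 1$ there is
a closed curve $(v,w)$ in $\Gamma_n$ such that $w$ and $w|_v$
are nonempty positive words of the same length.
\end{lemma}

\begin{proof}
Let $(x_t)$ be a diagram, and consider the columns
$v(i) := x_1(i)\ldots x_n(i) \in X^n$.
By \eqref{eq:follow} and the definition of $\cA(\Sigma)$,
\[
v(i)\cdot x_0(i) = v(i+1),
\qquad
x_0(i)|_{v(i)} = x_n(i).
\]
Choose $i < i'$ with $v(i) = v(i')$, and take $v := v(i)$ and
$w := x_0(i)\ldots x_0(i'-1)$.
\end{proof}

Suppose that $\Sigma$ has no diagram. Then it has no $R$-patch
for some $R$. Put $\lambda := 1 - 1/(2R)$.
Cut a reduced word $g$ into pieces of length $2R$ and a shorter remainder.
By Lemma~\ref{lem:fold} and \eqref{eq:cocycle},
\[
\ell(g|_v) \leq \lambda\,\ell(g) + 1
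\qquad\text{for all } g \in F,\ v \in X^R .
\]
Applying this to the powers of $g$ gives $\|g|_v\| \leq \lambda\|g\|$
for closed curves in $\Gamma_R$. Iterating it gives
$\lambda_n(\phi) \leq \lambda^{\lfloor n/R\rfloor}$, so $\rho(\phi) < 1$.

Suppose now that $\Sigma$ has a diagram. The curves of
Lemma~\ref{lem:curve} satisfy $\|w|_v\| = \|w\| > 0$,
so the correspondence is not expanding.
By recurrence there is $h \in F$ with $o^n\cdot h = v$.
The elements $g_k := hw^kh^{-1}$ belong to $\Dom\phi^n$,
and both $g_k$ and $\phi^n(g_k)$ have length $k\,\ell(w) + O(1)$.
Hence $\lambda_n(\phi) = 1$ for every $n$.
\end{proof}


\section{Networks and simulation}
\label{sec:sim}

We describe the rule of the cascade to be simulated by a Boolean circuit,
repeated periodically.

\begin{definition}
Let $1 \leq m < N$. A \emph{network} of size $N$ and width $m$
has the integers as its \emph{nodes}.
The node $k = gN + q$, where $0 \leq q < N$,
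belongs to \emph{generation} $g$.
It is a \emph{gate} if $q < N-m$, and it is \emph{register} number $r$
if $q = N-m+r$ with $0 \leq r < m$.
Each node $k$ has three \emph{inputs} $j_1(k), j_2(k), j_3(k) < k$,
and each gate $k$ has a function $\Phi_k \colon \{0,1\}^3 \to \{0,1\}$.
We require that:
\begin{itemize}
\item $j_b(k+N) = j_b(k)+N$ and $\Phi_{k+N} = \Phi_k$;
\item the inputs of a gate are gates of the same generation
or registers of the previous generation;
\item the inputs of a register are gates of the same generation.
\end{itemize}
\end{definition}

These conditions imply $0 < k - j_b(k) < N$.
If the registers of one generation are assigned the bits of
$Y \in (\bZ/2)^m$, then the gates of the next generation acquire values,
each gate applying its function to the values of its inputs.
The network \emph{computes} the cascade $(f,p^0,p^1)$ of width $m$
if, for all $Y$ and $r$, the three inputs of register $r$
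acquire the values $f_r(Y)$, $p^0_r(Y)$, $p^1_r(Y)$.

To each network $\cN$ of size $N = 2^n$ we shall associate
a cascade $\Sigma(\cN)$ of width $3n+7$ for which we have the following

\begin{proposition}
\label{prop:sim}
Suppose that $\cN$ computes the cascade $\Sigma'$.
\begin{itemize}
\item[(a)] If $\Sigma(\cN)$ has a diagram, then so does $\Sigma'$.
\item[(b)] If $\Sigma'$ has a strip of height $h \geq 0$,
then $\Sigma(\cN)$ has a strip of height $h+1$.
\end{itemize}
\end{proposition}

The idea is that row $t$ of $\Sigma(\cN)$ plays the role of node $t$.
A row can store a bit by adding it at one position
and adding it again at a later one.
For this the previous row must know the bit at both positions,
so the interval on which a bit is known shrinks from row to row.
We shall nest the intervals so that the circuit is evaluated before
they run out. A register makes only one addition per evaluation,
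and its value is then available on a long interval again.

\subsection{Slots and blocks}

Divide the positions $i \in \bZ$ into \emph{slots} of length $N$,
slot number $s$ being $\{Ns, \ldots, Ns+N-1\}$.
For $g,u \in \bZ$ put $B(g,u) := 4Nu - 2Ng$.
The \emph{block} $(g,u)$ consists of the $2N$ slots numbered
$B(g,u), \ldots, B(g,u)+2N-1$.
In this block the node $gN+q$ owns two slots:
its \emph{left slot}, numbered $B(g,u)+q$,
and its \emph{right slot}, numbered $B(g,u)+2N-1-q$.
The following facts are read off from these formulas.
\begin{itemize}
\item[(G1)] For each $g$, the blocks
$\ldots, (g+1,u), (g,u), (g+1,u+1), (g,u+1), \ldots$
partition $\bZ$, in this order.
\item[(G2)] If $j < k$ belong to generation $g$, then in each block $(g,u)$
both slots of $k$ lie strictly between the two slots of $j$.
\item[(G3)] The nodes $k$ and $k+2N$ have the same left slots
and the same right slots. These families of slots are invariant
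under $i \mapsto i + 4N^2$.
\end{itemize}

Let $t$ be a node of generation $g$ and let $Q$ be a slot.
By (G1), exactly one node of generation $g$ or $g+1$ owns $Q$.
We call it the \emph{client} of $(t,Q)$. Note that
\begin{equation}
\label{eq:client}
\text{if $k$ owns $Q$ and $j_b(k) < t \leq k$,
then $k$ is the client of $(t,Q)$,}
\end{equation}
because $t$ then belongs to the generation of $k$ or to the previous one.

\subsection{The rule}
\label{sec:rule}

A symbol of $\Sigma(\cN)$ consists of a \emph{header}
$(\alpha,c) \in \bZ/2N \times \bZ/4N^2$, written in binary,
a \emph{value bit} $z$, and three \emph{bus bits} $\beta_1,\beta_2,\beta_3$.
This makes $3n+7$ bits. To define the cascade we must say,
for each symbol $a = (\alpha',c',z',\beta'_1,\beta'_2,\beta'_3)$
of the previous row, which values it forbids in the current symbol
and what it adds to that symbol.

Choose integers $t \equiv \alpha'+1 \pmod{2N}$ and
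$i \equiv c' \pmod{4N^2}$. Let $Q$ be the slot containing $i$,
let $\omega$ be the last position of $Q$,
and let $k$ be the client of $(t,Q)$. For $b = 1,2,3$ put
\[
\sigma_b :=
\begin{cases}
z' & \text{if } j_b(k) = t-1,\\
\beta'_b & \text{otherwise.}
\end{cases}
\]
The rule has four parts.
\begin{itemize}
\item[(R1)] \emph{Header.} Each header bit is forbidden to differ from the
corresponding bit of $(\alpha'+1,c')$. We add $1$ to exactly those bits
in which $(\alpha'+1,c')$ and $(\alpha'+1,c'+1)$ differ.
\item[(R2)] \emph{Buses.} If $i$ is the first position of $Q$,
then $\beta_b = 1$ is forbidden. If $j_b(k) < t < k$ and
$i \in \{\omega-(k-t), \omega\}$, then $\sigma_b$ is added to $\beta_b$.
\item[(R3)] \emph{Gates.} Suppose that $k = t$ is a gate.
If $Q$ is a left slot of $t$ and $i$ is its first position,
then $z = 1$ is forbidden. If $i = \omega$, in a left or a right slot,
then $\Phi_t(\sigma_1,\sigma_2,\sigma_3)$ is added to $z$.
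\item[(R4)] \emph{Registers.} Suppose that $k = t$ is a register,
that $Q$ is a left slot of $t$, and that $i = \omega$.
Then $\sigma_1$ is added to $z$. Moreover, $z = 0$ is forbidden
if $\sigma_2 = 1$, and $z = 1$ is forbidden if $\sigma_3 = 1$.
\end{itemize}
Nothing else is added or forbidden.
By (G3) and the periodicity of $\cN$, the outcome does not depend
on the choice of $t$ and $i$. It is thus a function of $a$ alone,
and we have defined a cascade.

We say that an array $(x_t(i))_{t,i\in\bZ}$ of symbols is \emph{aligned}
if the header of $x_t(i)$ is $(t \bmod 2N,\, i \bmod 4N^2)$.
In an aligned array, the integers $t$ and $i$ used above may be taken
to be the actual coordinates of the current symbol.
Every aligned array satisfies (R1).

\subsection{Proof of Proposition~\ref{prop:sim}}

We first check that the buses deliver what they should.

\begin{lemma}
\label{lem:bus}
Consider an aligned array that satisfies \textup{(R2)}.
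Let $Q$ be a slot of the node $k$, and suppose that the value bit
of row $j_b(k)$ equals $y$ throughout $Q$.
Then $\sigma_b = y$ for row $k$ at the last position $\omega$ of $Q$.
\end{lemma}

\begin{proof}
By \eqref{eq:client}, $k$ is the client of $(t,Q)$ for all $t$ with
$j_b(k) < t \leq k$. We show by induction on such $t$ that
$\sigma_b = y$ for row $t$ at the positions $\omega-(k-t), \ldots, \omega$.
These positions lie in $Q$, since $k - t \leq N-2$.
For $t = j_b(k)+1$ the claim is the hypothesis.

Suppose that it holds for some $t < k$. In row $t$ the bit $\beta_b$
is $0$ at the first position of $Q$. Before $\omega$, the only addition
to it within $Q$ is the addition of $y$ at $\omega-(k-t)$.
Hence $\beta_b = y$ at the positions $\omega-(k-t)+1, \ldots, \omega$
of row $t$. This is the claim for $t+1$.
\end{proof}

\begin{proof}[Proof of \textup{(a)}]
Let $(x_t)$ be a diagram of $\Sigma(\cN)$. By (R1), increasing $t$ by one
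adds $(1,0)$ to the header, and increasing $i$ by one adds $(0,1)$.
After a translation we may therefore assume that the diagram is aligned.

Consider the row of register $r$ of generation $g$.
Define bit $r$ of $Y_g(u)$ to be the value bit of this row
at the last position of its left slot in the block $(g,u)$.
By (R4), the value bit changes only immediately after such positions.
It therefore equals bit $r$ of $Y_g(u)$ on the whole interval
that starts after the left slot in the block $(g,u-1)$
and ends with the left slot in the block $(g,u)$.
By (G1), this interval contains the block $(g+1,u)$.

Fix a block $(g,u)$. Assign the bits of $Y_{g-1}(u)$ to the registers
of generation $g-1$, and write $\val(j)$ for the resulting value of
such a register, or of a gate of generation $g$.
We claim that for each node $k$ of generation $g$ and each $b$:
\begin{equation}
\label{eq:inputs}
\begin{gathered}
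\text{the value bit of row $j_b(k)$ equals $\val(j_b(k))$}\\
\text{throughout both slots of $k$ in the block $(g,u)$.}
\end{gathered}
\end{equation}
We argue by induction on $k$. Put $j := j_b(k)$.
If $j$ is a register, then \eqref{eq:inputs} follows from
the previous paragraph, applied to generation $g-1$.
If $j$ is a gate, then by the inductive hypothesis for $j$ and
Lemma~\ref{lem:bus}, the bit added in row $j$ at the end of its left slot
is $\val(j)$. By (R3), the value bit is $0$ before this addition,
and the next addition occurs at the end of the right slot of $j$.
So (G2) gives \eqref{eq:inputs}.

Now let $k$ be register $r$ of generation $g$,
and write $\Sigma' = (f,p^0,p^1)$.
By \eqref{eq:inputs} and Lemma~\ref{lem:bus},
at the end of the left slot of $k$ in the block $(g,u)$ we have
\begin{equation}
\label{eq:sigma}
(\sigma_1,\sigma_2,\sigma_3) = (f_r,p^0_r,p^1_r)\big(Y_{g-1}(u)\big).
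\end{equation}
The value bit at this position is bit $r$ of $Y_g(u)$,
and at the next position it is bit $r$ of $Y_g(u+1)$.
Hence (R4), taken over all $r$ and $u$, says exactly that
the row $Y_g$ follows the row $Y_{g-1}$ in $\Sigma'$.
Thus $(Y_g)_{g\in\bZ}$ is a diagram of $\Sigma'$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Extend a strip $Y_0, \ldots, Y_h$ of $\Sigma'$ to an arbitrary sequence
of rows $(Y_g)_{g\in\bZ}$. For each block $(g,u)$, define $\val$
from $Y_{g-1}(u)$ as above. We construct an aligned array as follows.
\begin{itemize}
\item In the row of register $r$ of generation $g$, the value bit
is bit $r$ of $Y_g(u)$ on the interval that starts after its left slot
in the block $(g,u-1)$ and ends with its left slot in the block $(g,u)$.
\item In the row of a gate $j$ of generation $g$, the value bit
is $\val(j)$ on the interval that starts after its left slot
in the block $(g,u)$ and ends with its right slot in that block.
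Outside these intervals it is $0$.
\item Let $k$ be the client of $(t,Q)$. If $j_b(k) < t < k$,
then in row $t$ the bit $\beta_b$ equals $\val(j_b(k))$ on the last
$k-t$ positions of $Q$. Here $\val$ refers to the block
in which $k$ owns $Q$. All other bus bits are $0$.
\end{itemize}

By (G1) and (G2), this array satisfies \eqref{eq:inputs}.
Let $Q$ be a slot of $k$ and let $j_b(k) < t \leq k$.
Then $\sigma_b = \val(j_b(k))$ for row $t$ at the positions
$\omega-(k-t), \ldots, \omega$: for $t = j_b(k)+1$ this is
\eqref{eq:inputs}, and for larger $t$ it follows from \eqref{eq:client}
and the definition of the bus in row $t-1$.
Consequently the two additions in (R2) switch each bus on and off
exactly as we have prescribed, and the two additions in (R3)
do the same for the value bit of each gate.
The bits that (R2) and (R3) require to vanish do vanish,
since $k-t < N$. Finally \eqref{eq:sigma} holds, so (R4) is satisfied
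in generation $g$ whenever $Y_g$ follows $Y_{g-1}$.

We conclude that row $t$ follows row $t-1$ whenever $t$ is a gate
or belongs to one of the generations $1, \ldots, h$.
The node $(h+1)N$ is a gate, so this applies to $t = N, \ldots, (h+1)N$.
We have found a strip of height $hN+1 \geq h+1$.
\end{proof}


\section{Self-simulating cascades}
\label{sec:self}

A network of size $2^n$ gives a cascade whose width is only linear in $n$.
This leaves enough room for such a cascade to simulate
a slightly wider cascade of the same kind.
The present section exploits this to prove the following

\begin{proposition}
\label{prop:undec}
There is an algorithm which, given a Turing machine $M$, constructs
a cascade that has a diagram if and only if $M$ does not halt
on the empty input.
\end{proposition}

\subsection{Circuits}

Fix a universal Turing machine $\cU$ with a single one-sided tape.
Every algorithm has a binary \emph{code} $E$, and $\cU$ runs the code $E$
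on a given binary input with polynomial slowdown.
It then stays idle, with the output at the beginning of the tape.
We use the standard fact that computations are described by circuits
whose individual gates are easy to find;
a proof is recalled in Appendix~\ref{app:circuits}.

\begin{lemma}
\label{lem:circuit}
There is a constant $C$ with the following property.
For each binary word $w$ and all integers $m \geq 1$ and $T \geq |w|+3m$,
there is a circuit $\cC(w,m,T)$ with $m$ input bits and at most $CT^2$ gates,
each a function of three earlier gates or input bits.
On input $Y$, its $3m$ output gates give the first $3m$ tape bits of $\cU$
after $T$ steps on the input $wY$, provided that these cells contain bits.
Given $w$ and the binary expansions of $m$, $T$ and $k$,
one can find in polynomial time the function and the inputs
of the $k$-th gate, and the number of the $k$-th output gate.
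\end{lemma}

\subsection{A family of cascades}

Let $E$ be any code, let $M$ be a Turing machine written as a binary word,
and let $n \geq |E| + |M|$. Put
\[
N := 2^n, \qquad m := 3n+10, \qquad T_n := 2^{\lfloor n/3\rfloor}.
\]
Using a fixed self-delimiting encoding, let $w$ be the word
of length $O(n)$ such that the input $wY$ instructs $\cU$
to run the code $E$ on the data $(E,M,1^{n+1},Y)$.
There is an absolute constant $n_*$ such that
\[
T_n \geq |w|+3m
\quad\text{and}\quad
CT_n^2 \leq N-m
\qquad\text{whenever } n \geq n_* .
\]
We call $(E,M,n)$ \emph{admissible} if $n \geq |E|+|M|$ and $n \geq n_*$.

For an admissible triple, define a network $\cN(E,M,n)$
of size $N$ and width $m$. The gates of each generation are those of
$\cC(w,m,T_n)$, followed by as many constant gates as are needed;
such a gate $k$ has $k-1$ as all three of its inputs.
The input bits of the circuit are the registers of the previous generation.
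The inputs of register $r$ are the output gates numbered
$3r$, $3r+1$ and $3r+2$.

Now define a cascade $\Sigma(E,M,n)$ of width $3n+7$.
If $M$ halts on the empty input within $n$ steps, it is the
\emph{void} cascade, in which $f = 0$ and every value
of every bit is forbidden. Otherwise it is $\Sigma(\cN(E,M,n))$.

\begin{lemma}
\label{lem:poly}
There is an algorithm which, given $(E,M,1^n,a)$ with $(E,M,n)$ admissible
and $a$ a symbol of $\Sigma(E,M,n) = (f,p^0,p^1)$, outputs the triples
$(f_r(a),p^0_r(a),p^1_r(a))$ in the order of increasing $r$.
Its running time is bounded by a fixed polynomial in $n$.
\end{lemma}

\begin{proof}
First simulate $M$ for $n$ steps. If it halts, output the void rule.
Otherwise follow Section~\ref{sec:rule}.
The numbers $t$, $i$, $\omega$ and $k$ are obtained from the header of $a$
by arithmetic on numbers of $O(n)$ bits.
The only further information needed is the three inputs of $k$
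and, if $k$ is a gate, its function.
Lemma~\ref{lem:circuit} provides these in time polynomial in $n$.
\end{proof}

Observe that this algorithm never runs $E$.
It only copies $E$ into the word $w$, so its definition is not circular.

\subsection{The fixed point}

\begin{proof}[Proof of Proposition~\ref{prop:undec}]
From now on let $E$ be a code for the algorithm of Lemma~\ref{lem:poly}.
There is a constant $K$, independent of $M$, such that $\cU$ runs $E$
on each admissible input $(E,M,1^n,a)$ in at most $Kn^K$ steps.
Choose $n_0 \geq n_*$ so that $K(n+1)^K \leq T_n$ for all $n \geq n_0$.
Given $M$, put
\[
n(M) := n_0 + |E| + |M|,
\]
and for $n \geq n(M)$ abbreviate $\cN_n := \cN(E,M,n)$
and $\Sigma_n := \Sigma(E,M,n)$.

The cascade $\Sigma_{n+1}$ has width $3n+10$, which is the width of $\cN_n$.
On input $Y$, the circuit of $\cN_n$ gives the result of running $E$
on $(E,M,1^{n+1},Y)$ for $T_n$ steps of $\cU$.
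By the choice of $n_0$ this computation has finished,
and by the choice of $E$ its result is the rule of $\Sigma_{n+1}$ at $Y$.
Therefore
\begin{equation}
\label{eq:fixed}
\cN_n \text{ computes } \Sigma_{n+1}
\qquad\text{for every } n \geq n(M).
\end{equation}

The required cascade is $\Sigma_{n(M)}$. Since $E$ and $n_0$ do not
depend on $M$, its full table can be computed from $M$
by Lemma~\ref{lem:poly}.

Suppose that $M$ halts, and let $n_1$ be the least $n \geq n(M)$
such that it halts within $n$ steps.
Then $\Sigma_n = \Sigma(\cN_n)$ for $n(M) \leq n < n_1$.
If $\Sigma_{n(M)}$ had a diagram, then \eqref{eq:fixed} and
Proposition~\ref{prop:sim}(a) would give a diagram of $\Sigma_{n_1}$.
But $\Sigma_{n_1}$ is void.

Suppose that $M$ does not halt. Then $\Sigma_n = \Sigma(\cN_n)$
for all $n \geq n(M)$. Given $h$, start with a strip of height $0$
of $\Sigma_{n(M)+h}$, and apply Proposition~\ref{prop:sim}(b) $h$ times.
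This yields a strip of height $h$ of $\Sigma_{n(M)}$.
Thus $\Sigma_{n(M)}$ has patches of all sizes, and hence a diagram.
\end{proof}


\section{Application to virtual endomorphisms}
\label{sec:appl}

Theorem~\ref{thm:abstract} and Proposition~\ref{prop:undec} together give
the following more precise form of our result.

\begin{theorem}
\label{thm:precise}
There is an algorithm which, given a Turing machine $M$, constructs
a recurrent automaton $\cA_M$, with virtual endomorphism $\phi_M$,
such that the following holds.
If $M$ halts on the empty input, then the correspondence of $\cA_M$
is expanding and $\rho(\phi_M) < 1$.
If it does not halt, then the correspondence is not expanding
and $\rho(\phi_M) = 1$.
\end{theorem}

Since the halting problem is undecidable, this proves
the second statement of Theorem~\ref{thm:main}.
It also shows that contraction is undecidable for surjective
virtual endomorphisms of free groups, when the rank is part of the input.
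It remains to fix the group.

\subsection{A fixed group}

The next statement contains the first part of Theorem~\ref{thm:main}.

\begin{corollary}
\label{cor:large}
Let $G$ be a finitely generated large group.
No algorithm decides whether a given virtual endomorphism of $G$
is contracting.
\end{corollary}

\begin{proof}
Fix a subgroup $G_0$ of finite index in $G$ and an epimorphism $\kappa$
from $G_0$ onto the free group $F_2$ of rank $2$.
Since $F_2$ is free, there is a homomorphism $\iota \colon F_2 \to G_0$
with $\kappa\circ\iota = \mathrm{id}$.

Let $F$ be the free group of $\cA_M$, of rank $d \geq 2$.
We identify $F$ with a subgroup of index $d-1$ in $F_2$,
for instance the kernel of a map onto $\bZ/(d-1)$.
Then $\phi := \phi_M$ becomes a virtual endomorphism of $F_2$.
This does not change $\rho(\phi)$, because a subgroup of finite index
is undistorted. Define
\[
\psi := \iota\circ\phi\circ\kappa,
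\qquad
\Dom\psi := \kappa^{-1}(\Dom\phi).
\]
This is a virtual endomorphism of $G$. The maps $\kappa$ and $\iota$ are
fixed, and $\Dom\psi$ is a point stabilizer in an explicit finite action
of $G_0$. So the Schreier generators of $\Dom\psi$ and their images
can be computed from $M$.

We have $\psi^n = \iota\circ\phi^n\circ\kappa$
on $\Dom\psi^n = \kappa^{-1}(\Dom\phi^n)$.
Let $L$ be a Lipschitz constant for both $\kappa$ and $\iota$,
with lengths in $G_0$ measured in $G$. Then
$\lambda_n(\psi) \leq L^2\lambda_n(\phi)$.
Conversely, for $w \in \Dom\phi^n$ we have
$\ell(\iota(w)) \leq L\,\ell(w)$ and
\[
\ell(\phi^n(w)) = \ell\big(\kappa(\psi^n(\iota(w)))\big)
\leq L\,\ell\big(\psi^n(\iota(w))\big).
\]
As $\iota$ is injective, this gives $\lambda_n(\phi) \leq L^2\lambda_n(\psi)$.
Hence $\rho(\psi) = \rho(\phi_M)$, and $\psi$ is contracting
if and only if $M$ halts.
\end{proof}

\subsection{Levy cycles}

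\begin{corollary}
\label{cor:levy}
There is a recurrent automaton whose correspondence is not expanding
and has no Levy cycle.
\end{corollary}

\begin{proof}
We first recall why a Levy cycle $(v,g)$ rules out expansion.
Any conjugate $h^{-1}gh$ fixes $v\cdot h$, and its section there is
$(h|_v)^{-1}\,g|_v\,h|_v$, which is again conjugate to $g$.
By induction, $g$ fixes arbitrarily long words $v'$ such that
$g|_{v'}$ is conjugate to $g$.
Sections at fixed vertices do not increase $\|\cdot\|$,
so $\|g|_u\| = \|g\| > 0$ for every prefix $u$ of such a word.
This is incompatible with Definition~\ref{def:exp}.

Thus $\cA_M$ has no Levy cycle if $M$ halts.
On the other hand, a Levy cycle can be found by exhaustive search
whenever one exists. If $\cA_M$ had a Levy cycle for every non-halting $M$,
we could decide the halting problem by running this search alongside $M$.
So some non-halting $M$ gives the required automaton.
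\end{proof}


\section{Final remarks: Periodic versus aperiodic obstructions}

For Thurston maps, the topology of the sphere reduces the failure
of expansion to a periodic phenomenon \cite{BarDud18}.
Our examples show that graphs impose no such constraint.
In them, expansion is obstructed by a hierarchical tiling,
which can survive for any finite number of levels and then break down.
Replacing Levy cycles by a more elaborate notion would not help:
by Theorem~\ref{thm:precise}, no algorithmically checkable family of finite
certificates can witness the failure of expansion in all cases.

We end with the limits of what has been proved.
Our statements concern the free group itself,
and not its quotient by the kernel of the action on the words over $X$.
The virtual endomorphisms that we construct have large kernels,
and the argument says nothing about injective ones.
Finally, we have shown that the strict inequality $\rho(\phi) < 1$
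is undecidable, but the upper bound for $\rho(\phi_M)$ given by the proof
tends to $1$ as the halting time of $M$ grows.
Our result therefore does not decide whether $\rho(\phi)$
can be computed to any prescribed accuracy.


\appendix

\section{Circuits for computations}
\label{app:circuits}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
This is the usual tableau construction; see, e.g., \cite{AroBar09}.
In $T$ steps the head of $\cU$ stays within the cells $0, \ldots, T$.
For $0 \leq s, j \leq T$, let the \emph{record} $(s,j)$ consist of the
content of cell $j$ after $s$ steps, together with the state of $\cU$
if the head is there. A record is encoded by a fixed number of bits,
the first of which is the content of the cell whenever that is $0$ or $1$.

The record $(s+1,j)$ is a fixed function of the records
$(s,j-1)$, $(s,j)$ and $(s,j+1)$, where constant records are used
beyond the two ends. It is therefore computed by a fixed circuit.
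Each bit of a record $(0,j)$ is a constant, determined by $w$, $m$ and $j$,
or is a function of one input bit.
Allot the same number of gates to each record, adding constant gates
where necessary, and number the gates lexicographically by $s$, by $j$,
and by their place in the fixed circuit.
There are $O(T^2)$ gates in all, and the outputs are the first bits
of the records $(T,0), \ldots, (T,3m-1)$.
The three coordinates of a gate are recovered from its number
by division with remainder. Its function and its inputs are then found
by consulting the fixed circuit or one letter of $w$,
which takes polynomial time.
\end{proof}


\end{document}
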